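\documentclass[a4paper,12pt,twoside]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}
\numberwithin{equation}{section}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Qp}{\mathbb{Q}_{p}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\title{On finitely presented mod $p$ representations of $\GL_{2}(F)$}
\author{Claude}
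\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
Let $F$ be any non-archimedean local field of residual characteristic $p$. We prove a Nielsen--Schreier theorem for the mod $p$ representations of $\GL_{2}(F)$. It implies that every proper subrepresentation of a universal supersingular module is filtered by compact inductions. It also implies that the finitely presented representations are derived equivalent to a \emph{noetherian} abelian category, in which the universal supersingular modules are \emph{simple}.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}
Let $F$ be a non-archimedean local field of residual characteristic $p$. The supersingular representations of $\GL_{2}(F)$ over $\overline{\mathbb{F}}_{p}$ are, up to twist, the irreducible quotients of the \emph{universal supersingular modules} $\pi(\sigma)=(\ind_{KZ}^{G}\sigma)/(T)$ of Barthel and Livn\'e \cite{bl94}. For $F=\Qp$ the theory rests on two finiteness theorems. Breuil proved that $\pi(\sigma)$ is irreducible \cite{bre03}, and Dotto, Emerton and Gee proved, for $p\geq5$, that finitely generated representations are noetherian \cite{deg22}. Both statements are false for every other field, because a supersingular representation is then never finitely presented \cite{hu12,schr15,wu21}. Constructions with diagrams show how badly they fail. The module $\pi(\sigma)$ can have infinitely many admissible irreducible quotients \cite{bp12,she22}, and there are irreducible representations which are not admissible \cite{gls23,ls26}.

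The categorical Langlands conjecture of Emerton, Gee and Hellmann \cite{egh22} suggests that one should study finitely presented representations instead of irreducible ones. For $p$-adic $F$, it predicts that their derived category embeds in the derived category of coherent sheaves on a noetherian formal stack. The case $F=\Qp$ is treated in \cite{deg26}. For other fields, the only general structure theorem known to us is that of Shotton \cite{sho20}: if $F$ has characteristic $0$, the finitely presented representations form an abelian category $\cA$.

In this paper we show that the two finiteness theorems hold for all $F$ and all $p$ after a change of $t$-structure. We construct a \emph{noetherian} abelian category $\cB$ with $D^{b}(\cB)\simeq D^{b}(\cA)$ in which every $\pi(\sigma)$ is a \emph{simple} object (see Theorem \ref{main}). The category $\cB$ resembles that of coherent sheaves on a curve. It has a Serre subcategory $\cS$ of actual representations, which we call \emph{semistable}, and all objects of $\cS$ and of $\cB/\cS$ have finite length. The simplicity of $\pi(\sigma)$ comes from a concrete fact: every proper subrepresentation of $\pi(\sigma)$ is filtered by compact inductions (see Theorem \ref{universal}). Thus, for $F\neq\Qp$, the module $\pi(\sigma)$ has no irreducible subrepresentation and no non-zero admissible one. We also find all homomorphisms between universal supersingular modules, and we parametrize all their quotients (see Corollaries \ref{homs} and \ref{paths}). Next, the endomorphism ring of any finitely presented representation satisfies a polynomial identity, as the categorical conjecture requires (see Corollary \ref{pi}). Finally, an integral locally algebraic principal series has a reduction modulo $p$ of finite length in $\cS$, with well-defined Jordan--H\"older factors (see Theorem \ref{reduction}).

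All of this follows from one statement about diagrams. If $\tau$ is a subrepresentation of the homology $H_{0}(D)$ of a diagram $D$, then the quotient of $\tau$ by the part generated inside $D$ is filtered by compact inductions (see Theorem \ref{NS}). Apart from a free part, therefore, a subrepresentation is visible in $D$, and $D$ can be taken finite-dimensional when $H_{0}(D)$ is finitely presented.

We close by indicating what is borrowed and what is left open. The model for Sections 1 and 2 is the theory of modules over free algebras and coproducts due to Cohn \cite{coh06} and Bergman \cite{ber74}. In particular, the notion of a bound module and the finiteness of its $\Hom$ spaces are Cohn's in that setting. Our reflection of a diagram is modelled on \cite{bgp73}, and filtrations by balls in the tree are also used by Hu \cite{hu12}. Stability is in the sense of King \cite{kin94}, tilting is due to Happel, Reiten and Smal\o\ \cite{hrs96}, and noetherian tilts appear in Bridgeland's work \cite{bri08}. Earlier work on the inside of $\pi(\sigma)$ computes its pro-$p$ Iwahori invariants under hypotheses on $F$ and $\sigma$ \cite{sch14,hen19,cjs26}, and gives some cases of Corollary \ref{homs}. We do not classify the simple objects of $\cB$. Nor do we construct the functor of \cite{egh22}, or claim that it would carry $\cB$ to sheaves in a single degree.

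\medskip
\noindent\textbf{Notation and convention}: There is no restriction on $p$ or on the characteristic of $F$. Let $\varpi$ be a uniformizer, and let $q=p^{f}$ be the order of the residue field. Put $G=\GL_{2}(F)$ and $K=\GL_{2}(\mathcal{O}_{F})$. We write $Z$ for the center, $I$ for the standard Iwahori subgroup, $I(1)$ for its pro-$p$ radical, and $N$ for the group generated by $I$ and $\Pi=\left(\begin{smallmatrix}0&1\\ \varpi&0\end{smallmatrix}\right)$. The barycentric subdivision of the Bruhat--Tits tree has vertex set $G/KZ\sqcup G/N$ and edge set $G/IZ$.

Unless we say otherwise, representations are smooth, $\varpi$ acts trivially on them, and the coefficient field $k$ has characteristic $p$. Whenever weights are mentioned, $k=\overline{\mathbb{F}}_{p}$. For an open subgroup $H$ we put $\ind_{H}^{G}W=k[G]\otimes_{k[H]}W$.

A \emph{weight} $\sigma$ is an irreducible representation of $KZ$. It has dimension at most $q$, and $\sigma^{I(1)}$ is a line on which $I$ acts by a character $\chi(\sigma)$. Let $\chi^{s}$ denote the conjugate of a character $\chi$ of $I$ by $\Pi$. We call $\sigma$ \emph{generic} if $\chi(\sigma)\neq\chi(\sigma)^{s}$. The other weights are the twists of the trivial and the Steinberg representation of $\GL_{2}(\mathbb{F}_{q})$. One has $\End_{G}(\ind_{KZ}^{G}\sigma)=k[T]$, and $\pi(\sigma)$ is the cokernel of $T$. For these facts see \cite{bl94}.

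\section{Subrepresentations and diagrams}

Smoothness and the characteristic of $k$ play no role in this section. It is convenient to treat the groups $KZ$ and $N$ symmetrically.

\begin{definition}
A \emph{pair} $P=(A_{0},A_{1})$ consists of an ordering $(G_{0},G_{1})$ of the groups $KZ$ and $N$, a representation $A_{i}$ of $G_{i}$ for $i=0,1$, and an $IZ$-equivariant injection $A_{0}\hookrightarrow A_{1}$. We call $A_{0}$ the \emph{small term} and $A_{1}$ the \emph{large term}. A subpair $(B_{0},B_{1})$ is \emph{saturated} if $B_{0}=B_{1}\cap A_{0}$, that is, if the quotient is again a pair.
\end{definition}

A pair with $G_{1}=KZ$ is a diagram in the sense of \cite[\S 9]{bp12} whose structure map is injective. All our diagrams are of this kind. As is customary, we denote their large term by $D_{0}$ and their small term by $D_{1}$.

The \emph{homology} $H_{0}(P)$ of a pair is the cokernel of
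\[
\partial:\ind_{IZ}^{G}A_{0}\longrightarrow\ind_{G_{0}}^{G}A_{0}\oplus\ind_{G_{1}}^{G}A_{1},\qquad g\otimes a\longmapsto(g\otimes a,-g\otimes a).
\]
So a $G$-map $H_{0}(P)\to\pi$ is the same thing as a $G_{1}$-map $A_{1}\to\pi$ whose restriction to $A_{0}$ is $G_{0}$-equivariant. In particular $H_{0}(0,W)=\ind_{G_{1}}^{G}W$. The \emph{reflection} of $P$ is $P^{+}=(A_{1},A_{2})$, where $A_{2}$ is the $G_{0}$-representation
\[
A_{2}=\big(\ind_{IZ}^{G_{0}}A_{1}\big)\big/\ker\big(\ind_{IZ}^{G_{0}}A_{0}\to A_{0}\big).
\]

\begin{lemma}\label{pairs}
Let $P=(A_{0},A_{1})$ be a pair.
\begin{enumerate}
\item The maps $\partial$ and $A_{1}\to H_{0}(P)$ are injective.
\item If $Q\subseteq P$ is saturated, then $0\to H_{0}(Q)\to H_{0}(P)\to H_{0}(P/Q)\to0$ is exact.
\item $P^{+}$ is a pair, $H_{0}(P^{+})=H_{0}(P)$, and $A_{2}$ is the $G_{0}$-span of $A_{1}$ in $H_{0}(P)$.
\end{enumerate}
\end{lemma}
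\begin{proof}
(1) The source of $\partial$ is a direct sum over the edges of the subdivided tree, and the target is a direct sum over its vertices. Each edge space injects into the two adjacent vertex spaces. Let $c\neq0$ lie in the source. Its support is a finite non-empty forest, so it has at least two leaves, and $\partial c$ is non-zero at each leaf. Thus $\partial c$ is neither zero nor supported at a single vertex.

(2) Apply the snake lemma and (1).

(3) A $G_{0}$-map $A_{2}\to\pi$ is the same thing as an $IZ$-map $A_{1}\to\pi$ whose restriction to $A_{0}$ is $G_{0}$-equivariant. Hence the injection $A_{1}\to H_{0}(P)$ factors through $A_{2}$, so $P^{+}$ is a pair. It also follows that $H_{0}(P)$ and $H_{0}(P^{+})$ represent the same functor. The last claim follows from (1) applied to $P^{+}$.
\end{proof}

Repeated reflection produces subspaces $A_{0}\subseteq A_{1}\subseteq A_{2}\subseteq\cdots$ of $H_{0}(P)$. Here $A_{n}$ is stable under $G_{n}$, the groups being indexed modulo $2$, and $H_{0}(A_{n-1},A_{n})=H_{0}(P)$. The union of the $A_{n}$ is $H_{0}(P)$, because $KZ$ and $N$ generate $G$.

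\begin{definition}
A representation $\tau$ of $G$ is \emph{free} if it is the union of subrepresentations $0=\tau_{0}\subseteq\tau_{1}\subseteq\cdots$ such that each $\tau_{n+1}/\tau_{n}$ is compactly induced from $KZ$ or from $N$.
\end{definition}

The filtration need not split, and a free representation need not be projective. For a subrepresentation $\tau$ of $H_{0}(P)$, we write $\tau\cap P$ for the saturated subpair $(\tau\cap A_{0},\tau\cap A_{1})$.

\begin{theorem}\label{NS}
Let $\tau$ be a subrepresentation of $H_{0}(P)$. Put $B_{n}=\tau\cap A_{n}$, and let $\tau_{n}$ be the subrepresentation generated by $B_{n}$. For all $n\geq1$,
\[
\tau_{n}=H_{0}(B_{n-1},B_{n})\qquad\text{and}\qquad\tau_{n+1}/\tau_{n}\cong\ind_{G_{n+1}}^{G}\big(B_{n+1}/B_{n}^{+}\big),
\]
where $B_{n}^{+}$ is the $G_{n+1}$-span of $B_{n}$. In particular, $\tau/H_{0}(\tau\cap P)$ is free. If $\tau$ meets the small term of $P$ trivially, then $\tau$ itself is free.
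\end{theorem}
\begin{proof}
The subpair $(B_{n-1},B_{n})$ of $(A_{n-1},A_{n})$ is saturated. By Lemma \ref{pairs} (2), its homology injects into $H_{0}(P)$, and the image is $\tau_{n}$. Lemma \ref{pairs} (3) now gives $\tau_{n}=H_{0}(B_{n},B_{n}^{+})$. The pair $(B_{n},B_{n}^{+})$ is a saturated subpair of $(B_{n},B_{n+1})$, with quotient $(0,B_{n+1}/B_{n}^{+})$. A second application of Lemma \ref{pairs} (2) gives the formula for $\tau_{n+1}/\tau_{n}$. Finally, $\tau$ is the union of the $\tau_{n}$, and $\tau_{1}=\ind_{G_{1}}^{G}B_{1}$ if $B_{0}=0$.
\end{proof}

Taking $P=(0,W)$, we see that every subrepresentation of a compact induction from $KZ$ or $N$ is free.

\section{Finitely presented representations}

A representation of $G$ is \emph{finitely presented} if it is the cokernel of a map $\ind_{KZ}^{G}W_{1}\to\ind_{KZ}^{G}W_{0}$ with $W_{0}$ and $W_{1}$ finite-dimensional. Let $\cA$ be the category of such representations. A pair is \emph{finite} if its terms are finite-dimensional.

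We fix a Schottky subgroup $\Delta\subseteq G$ as follows. Let $x_{0},x_{1}$ be adjacent vertices of the Bruhat--Tits tree. Let $y_{1},\ldots,y_{q}$ be the other neighbours of $x_{0}$, and let $z_{1},\ldots,z_{q}$ be the other neighbours of $x_{1}$. Choose $g_{j}\in G$ with $g_{j}x_{0}=z_{j}$ and $g_{j}y_{j}=x_{1}$. The fundamental group $\Delta$ of the graph with two vertices joined by $q+1$ edges is free of rank $q$, and we send its standard generators to the $g_{j}$. The resulting equivariant map from the universal cover of the graph to the tree is locally bijective, hence an isomorphism. So $\Delta$ embeds in $G$ and acts freely on $G/KZ$, $G/N$ and $G/IZ$, with $2$, $q+1$ and $2(q+1)$ orbits respectively. In particular, a finite-dimensional representation of one of these three subgroups induces a free $k[\Delta]$-module of finite rank.

\begin{proposition}\label{abelian}
For a representation $\pi$ of $G$, the following are equivalent:
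\begin{enumerate}
\item $\pi$ is finitely presented;
\item $\pi$ is the homology of a finite diagram;
\item $\pi$ is a finitely presented $k[\Delta]$-module.
\end{enumerate}
The category $\cA$ is closed under finitely generated subrepresentations, kernels, cokernels and extensions.
\end{proposition}
\begin{proof}
Let $P$ be a finite pair, and let $\tau\subseteq H_{0}(P)$ be finitely generated. In the notation of Theorem \ref{NS}, $\tau=\tau_{n}$ for all large $n$. Hence $\tau$ and $H_{0}(P)/\tau$ are homologies of finite pairs, and of finite diagrams for the right parity of $n$. Taking $P=(0,W_{0})$ shows that (1) implies (2). Lemma \ref{pairs} (1) shows that (2) implies (3). If (3) holds, then $\pi$ is a quotient of some $\ind_{KZ}^{G}W_{0}$ with $W_{0}$ finite-dimensional. The kernel is finitely generated over $\Delta$, hence over $G$, and (1) follows.

We have seen that $\cA$ is closed under finitely generated subrepresentations and under quotients by them. By (3), it is closed under extensions, and the kernel of a surjection between two of its objects is finitely generated.
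\end{proof}

In characteristic $0$ this recovers the theorem of \cite{sho20}. Define the \emph{Euler characteristic} of $\pi\in\cA$ by
\[
e(\pi)=\dim H_{0}(\Delta,\pi)-\dim H_{1}(\Delta,\pi).
\]
It is additive in short exact sequences, since $\Delta$ is free. For a finite diagram $D$, Lemma \ref{pairs} (1) gives
\begin{equation}\label{euler}
e(D):=e(H_{0}(D))=2\dim D_{0}-(q+1)\dim D_{1}.
\end{equation}
A free representation is free as a $k[\Delta]$-module. So a non-zero free object of $\cA$ has $e>0$, and its filtration is finite with finite-dimensional inducing representations. The free objects of $\cA$ are closed under extensions. By Theorem \ref{NS}, applied to each graded piece, they are also closed under subobjects.

\begin{lemma}\label{inequalities}
Let $D$ be a finite diagram.
\begin{enumerate}
\item If $\tau\subseteq H_{0}(D)$ is finitely generated, then $e(\tau)\geq e(\tau\cap D)\geq-(q+1)\dim D_{1}$.
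\item If a subdiagram $B\subseteq D$ generates $\tau\subseteq H_{0}(D)$, then $e(B)\geq e(\tau)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), the quotient $\tau/H_{0}(\tau\cap D)$ is free by Theorem \ref{NS}. For (2), the kernel of $H_{0}(B)\to\tau$ meets $B$ trivially, so it is free by the same theorem.
\end{proof}

\begin{definition}
An object of $\cA$ is \emph{bound} if it has no non-zero free quotient.
\end{definition}

Equivalently, it admits no non-zero map to a free object of $\cA$.

\begin{theorem}\label{bound}
Let $D$ and $D'$ be finite diagrams, and put $\pi=H_{0}(D)$ and $\pi'=H_{0}(D')$.
\begin{enumerate}
\item Every bound subrepresentation $\tau\subseteq\pi$ equals $H_{0}(\tau\cap D)$. Hence a chain of bound subrepresentations of $\pi$ has length at most $\dim D_{0}$.
\item If $\pi$ is bound, then $\dim\Hom_{G}(\pi,\pi')\leq\dim D_{0}\cdot\dim D_{0}'$. In particular, the Krull--Schmidt theorem holds for bound representations.
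\item There is a largest bound subrepresentation $\pi_{b}\subseteq\pi$, and $\pi/\pi_{b}$ is free.
\end{enumerate}
\end{theorem}
\begin{proof}
(1) The quotient $\tau/H_{0}(\tau\cap D)$ is free, and hence zero.

(2) Given $\varphi_{1},\ldots,\varphi_{m}\in\Hom_{G}(\pi,\pi')$, consider the embedding
\[
(\mathrm{id},\varphi_{1},\ldots,\varphi_{m}):\pi\longrightarrow\pi\oplus(\pi')^{m}=H_{0}(D\oplus(D')^{m}).
\]
Its image is bound. By (1), the space
\[
X=\{x\in D_{0}:\varphi_{j}(x)\in D_{0}'\text{ for all }j\}
\]
generates $\pi$. Choose the $\varphi_{j}$ so that $\dim X$ is as small as possible. Then every $\varphi\in\Hom_{G}(\pi,\pi')$ maps $X$ into $D_{0}'$, since otherwise we could add $\varphi$ to the list. Thus $\Hom_{G}(\pi,\pi')$ embeds in $\Hom_{k}(X,D_{0}')$.

(3) By Lemma \ref{inequalities} (1), we can choose a subobject $\pi_{b}$ with $e(\pi_{b})$ minimal among those for which $\pi/\pi_{b}$ is free. The kernel of a surjection from $\pi_{b}$ onto a non-zero free representation would contradict minimality. So $\pi_{b}$ is bound. Every bound subrepresentation maps to zero in $\pi/\pi_{b}$.
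\end{proof}

\begin{corollary}\label{pi}
Let $k=\overline{\mathbb{F}}_{p}$ and $\pi\in\cA$. Modulo a nilpotent ideal, $\End_{G}(\pi)$ embeds in an algebra which is finite over a central image of $k[T]$. In particular, it satisfies a polynomial identity.
\end{corollary}
\begin{proof}
Put $\rho=\pi/\pi_{b}$. The map $\End_{G}(\pi)\to\End_{G}(\pi_{b})\times\End_{G}(\rho)$ has a kernel of square zero, and $\End_{G}(\pi_{b})$ is finite-dimensional. So it is enough to treat $\rho$.

For weights $\sigma$ and $\sigma'$, the $k[T]$-module $\Hom_{K}(\sigma,\ind_{KZ}^{G}\sigma')$ is finitely generated. Indeed, the Satake transform embeds it in a free module of rank one (see \cite{bl94} and \cite[\S 6]{her11}). Each graded piece of $\rho$ embeds in some $\ind_{KZ}^{G}W$ with $W$ finite-dimensional, because $\ind_{N}^{G}W'\subseteq\ind_{IZ}^{G}W'$. By left exactness, $Y=\bigoplus_{\sigma}\Hom_{K}(\sigma,\rho)$ is a finitely generated $k[T]$-module.

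An element of the kernel of $\End_{G}(\rho)\to\End_{k[T]}(Y)$ kills the $K$-socle of $\rho$. It therefore lowers the socle filtration by one step. Since $\rho$ is generated by a finite step of that filtration, the kernel is nilpotent.
\end{proof}

\begin{remark}
The endomorphism ring of a bounded complex of coherent sheaves on a noetherian stack satisfies a polynomial identity. So Corollary \ref{pi} confirms a consequence of the full faithfulness conjectured in \cite{egh22}.
\end{remark}

\section{Universal supersingular modules}

Let $\sigma$ be a weight, viewed inside $\ind_{KZ}^{G}\sigma$, and let $v$ span $\sigma^{I(1)}$. The element
\[
S=\sum_{a\in\mathbb{F}_{q}}\begin{pmatrix}[a]&1\\1&0\end{pmatrix}\in k[G]
\]
preserves $I(1)$-invariants. Write $\sigma$ as a tensor product of Frobenius twists of symmetric powers and a power of the determinant. Twisting by a tame character of the determinant only rescales $S$, $\Pi$ and $T$. So for the computations below we may assume that the determinant factor is trivial. The formula for $T$ in \cite{bl94} and the values of the sums $\sum_{a}a^{j}$ then give
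\begin{equation}\label{formulas}
Tv=\begin{cases}S\Pi v+\Pi v&\text{if $\sigma$ is trivial,}\\ S\Pi v&\text{otherwise,}\end{cases}
\qquad
Sv=\begin{cases}-v&\text{if $\sigma$ is Steinberg,}\\0&\text{otherwise.}\end{cases}
\end{equation}
Let $R\subseteq k[G]$ be the subalgebra generated by $N$ and $S$.

\begin{lemma}\label{core}
We have $\pi(\sigma)=H_{0}(D(\sigma))$ for a finite diagram $D(\sigma)$ with small term $\sigma\oplus\Pi\sigma$, and $e(\pi(\sigma))=0$. The $I(1)$-invariants $M=kv\oplus k\Pi v$ of the small term form a simple $R$-submodule of $\pi(\sigma)$. The only lines in $M$ stable under both $I$ and $S$ are $kv$ and $k\Pi v$.
\end{lemma}
\begin{proof}
Reflecting $(0,\sigma)$ twice gives a diagram $(A_{2},A_{3})$ with homology $\ind_{KZ}^{G}\sigma$. Here $A_{2}=\sigma\oplus\Pi\sigma$, and $A_{3}$ consists of the elements supported within distance one of the standard vertex. We have $T\sigma\subseteq A_{3}$. If $T\sigma\cap A_{2}$ were non-zero, it would contain an $I(1)$-invariant vector, and hence $Tv$. But \eqref{formulas} shows that $Tv$ is non-zero at $q$ vertices outside the standard edge. So $(0,T\sigma)$ is saturated, and we take $D(\sigma)=(A_{2},A_{3}/T\sigma)$. Lemma \ref{pairs} (2) gives an exact sequence
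\[
0\longrightarrow\ind_{KZ}^{G}\sigma\xrightarrow{\ T\ }\ind_{KZ}^{G}\sigma\longrightarrow H_{0}(D(\sigma))\longrightarrow0,
\]
which proves the first sentence.

By \eqref{formulas}, $v$ and $\Pi v$ are eigenvectors of $S$ in $\pi(\sigma)$. They are also eigenvectors of $I$. If $\sigma$ is generic, their $I$-characters differ. Otherwise their $S$-eigenvalues differ. Since $\Pi$ interchanges them, the remaining claims follow.
\end{proof}

\begin{theorem}\label{universal}
For every $F$ and every weight $\sigma$, each proper subrepresentation of $\pi(\sigma)$ is free.
\end{theorem}
\begin{proof}
Suppose that a subrepresentation $\tau$ meets the small term of $D(\sigma)$ non-trivially. As $I(1)$ is a pro-$p$ group, $\tau$ meets $M$ non-trivially. By Lemma \ref{core} it contains $v$, so $\tau=\pi(\sigma)$. Hence a proper subrepresentation meets the small term trivially, and Theorem \ref{NS} shows that it is free.
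\end{proof}

\begin{corollary}\label{nosub}
Every non-zero proper subrepresentation of $\pi(\sigma)$ contains $\ind_{KZ}^{G}\sigma'$ for some weight $\sigma'$. If $F\neq\Qp$, then $\pi(\sigma)$ has no irreducible subrepresentation and no non-zero admissible subrepresentation.
\end{corollary}
\begin{proof}
For the first claim, it is enough to embed some $\ind_{KZ}^{G}\sigma'$ in $\ind_{N}^{G}W$ when $W\neq0$. The latter is the homology of $(W,\ind_{IZ}^{KZ}W)$. Let $\sigma'$ be a weight in the large term. A non-zero $I$-stable subspace of $W$ spans a $K$-representation of dimension at least $q+1$, so $\sigma'\cap W=0$. Now apply Lemma \ref{pairs} (2) to $(0,\sigma')$.

The representation $\ind_{KZ}^{G}\sigma'$ is reducible and not admissible. If $F\neq\Qp$, then $\pi(\sigma)$ is reducible, because supersingular representations are not finitely presented \cite{hu12,wu21}. The second claim follows.
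\end{proof}

For $F=\Qp$, the first claim deduces the irreducibility of $\pi(\sigma)$ from its admissibility. Breuil's classification of the intertwining operators also has a counterpart for all $F$. The socle of $\ind_{I}^{K}\chi(\sigma)^{s}$ contains $\sigma$ once. The quotient by $\sigma$ is irreducible exactly when $f=1$ or $\sigma$ is not generic \cite[\S 2]{bp12}. In these cases we denote it by $\sigma^{[s]}$.

\begin{corollary}\label{homs}
The space $\Hom_{G}(\pi(\sigma'),\pi(\sigma))$ has dimension at most one, and its non-zero elements are isomorphisms. It is non-zero if and only if $\sigma'\cong\sigma$, or else $\sigma'\cong\sigma^{[s]}$ and either $f=1$ or $\sigma$ is not generic.
\end{corollary}
\begin{proof}
Let $\varphi:\pi(\sigma')\to\pi(\sigma)$ be non-zero, and let $v'$ and $M'$ be attached to $\sigma'$. The graph of $\varphi$ is a non-zero subrepresentation of $H_{0}(D(\sigma')\oplus D(\sigma))$ with $e=0$. So it is not free. By Theorem \ref{NS} it meets the small term non-trivially, and hence also $M'\oplus M$. Thus $\varphi$ sends some non-zero element of $M'$ into $M$. Since $M'$ and $M$ are simple and $M'$ generates $\pi(\sigma')$, the map $\varphi$ restricts to an isomorphism $M'\to M$. Schur's lemma bounds the dimension, and $\varphi$ is surjective. Its kernel is free with $e=0$, so it is zero.

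By Lemma \ref{core}, $\varphi(v')$ is a multiple of $v$ or of $\Pi v$. In the first case $\sigma'\cong\sigma$. In the second case $\sigma'$ is the $K$-span of $\Pi v$ in $\pi(\sigma)$, which is $(\ind_{I}^{K}\chi(\sigma)^{s})/\sigma$. Conversely, suppose that this span is a weight $\sigma'$. By \eqref{formulas} for $\sigma'$, the corresponding map $\ind_{KZ}^{G}\sigma'\to\pi(\sigma)$ sends $Tv'$ to $Sv+v$ if $\sigma$ is Steinberg, and to a multiple of $Sv$ otherwise. In both cases this is zero, so the map factors through $\pi(\sigma')$.
\end{proof}

We can also list all quotients of $\pi(\sigma)$. Put $P_{0}=D(\sigma)$. A \emph{path} is a sequence $(W_{n})_{n\geq0}$ built as follows. Given the finite pair $P_{n}$, choose any subrepresentation $W_{n}$ of its large term which meets its small term trivially, and put $P_{n+1}=(P_{n}/(0,W_{n}))^{+}$. By Lemma \ref{pairs}, there are surjections $H_{0}(P_{n})\to H_{0}(P_{n+1})$. No other condition is imposed, so every finite sequence of choices can be continued.

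\begin{corollary}\label{paths}
Sending a path to the kernel of $\pi(\sigma)\to\varinjlim H_{0}(P_{n})$ is a bijection from paths to proper subrepresentations of $\pi(\sigma)$. If each $W_{n}$ is maximal among the allowed choices, then $\varinjlim H_{0}(P_{n})$ is irreducible.
\end{corollary}
\begin{proof}
The large term of $P_{n}/(0,W_{n})$ is the small term of $P_{n+1}$, and so it injects into the large term of $P_{n+1}/(0,W_{n+1})$. The direct limit is the union of these spaces. It is therefore non-zero, and $W_{n}$ is the kernel of the map from the large term of $P_{n}$ to the limit. So the kernel of the map from $\pi(\sigma)$ determines the path.

Conversely, let $\tau$ be a proper subrepresentation. Define $W_{n}$ inductively as the kernel of the map from the large term of $P_{n}$ to $\pi(\sigma)/\tau$. It meets the small term trivially. This holds for $n=0$ by the proof of Theorem \ref{universal}, and for $n>0$ by construction. The resulting map $\varinjlim H_{0}(P_{n})\to\pi(\sigma)/\tau$ is bijective.

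Finally, suppose that the $W_{n}$ are maximal and that $\tau\subseteq\tau'\subsetneq\pi(\sigma)$. By induction on $n$, the paths of $\tau$ and $\tau'$ agree. Hence $\tau=\tau'$.
\end{proof}

\section{Semistable representations}

If $F\neq\Qp$, then $\cA$ is not noetherian. Indeed, a maximal proper subrepresentation of $\pi(\sigma)$ is not finitely generated \cite{hu12,wu21}. We now repair this.

\begin{definition}
Let $\cF$ be the class of $\pi\in\cA$ such that $e(\tau)\geq0$ for every subobject $\tau$. Let $\cT$ be the class of $\pi\in\cA$ such that $e(\rho)<0$ for every non-zero quotient object $\rho$. We call $\pi$ \emph{semistable} if $\pi\in\cF$ and $e(\pi)=0$. A semistable $\pi\neq0$ is \emph{stable} if $e(\tau)>0$ for every subobject $0\neq\tau\subsetneq\pi$. The semistable representations form a full subcategory $\cS$.
\end{definition}

\begin{lemma}\label{torsion}
The pair $(\cT,\cF)$ is a torsion pair in $\cA$. Every object of $\cA$ is a quotient of an object of $\cF$, and every semistable representation is bound.
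\end{lemma}
\begin{proof}
Looking at images shows that there are no non-zero maps from $\cT$ to $\cF$. Let $\pi\in\cA$. By Lemma \ref{inequalities} (1), $e$ attains a minimum on the subobjects of $\pi$. A subobject attaining it is bound, because the kernel of a surjection onto a non-zero free representation has smaller $e$. By Theorem \ref{bound} (1), there is such a subobject $\tau$ which is minimal for inclusion. Then $\tau\in\cT$ and $\pi/\tau\in\cF$. If $\pi$ is semistable, then $\pi$ itself attains the minimum, so it is bound. Lastly, free objects lie in $\cF$, and every object of $\cA$ is a quotient of one.
\end{proof}

Define
\[
\cB=\{C\in D^{b}(\cA):H^{0}(C)\in\cF,\ H^{1}(C)\in\cT,\ H^{i}(C)=0\text{ for }i\neq0,1\}.
\]
For any torsion pair, this is the heart of a bounded $t$-structure on $D^{b}(\cA)$ \cite[Proposition I.2.1]{hrs96}. If every object is a quotient of an object of $\cF$, then moreover $D^{b}(\cB)\simeq D^{b}(\cA)$; see \cite[Theorem I.3.3]{hrs96} and \cite[Proposition 5.4.3]{bv03}. Note that $\cB$ contains $\cF$, and in particular all the compact inductions in $\cA$.

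\begin{theorem}\label{main}
Let $F$ be any non-archimedean local field.
\begin{enumerate}
\item The abelian category $\cB$ is noetherian, and $D^{b}(\cB)\simeq D^{b}(\cA)$.
\item The category $\cS$ is a Serre subcategory of $\cB$, and its $\Hom$ spaces are finite-dimensional. Every object of $\cS$, and every object of $\cB/\cS$, has finite length.
\item The simple objects of $\cS$ are the stable representations. Every universal supersingular module $\pi(\sigma)$ is stable, and hence is a simple object of $\cB$.
\end{enumerate}
\end{theorem}
\begin{proof}
The function $e(C)=e(H^{0}(C))-e(H^{1}(C))$ is additive on $\cB$ and takes values in $\mathbb{Z}_{\geq0}$. It vanishes exactly on $\cS$. So $\cS$ is a Serre subcategory, and an object $C$ has length at most $e(C)$ in $\cB/\cS$.

A short exact sequence in $\cB$ with all terms in $\cF$ is the same thing as a short exact sequence in $\cA$ with all terms in $\cF$. If $\pi\in\cS$ and $\tau\subseteq\pi$ is a subobject in $\cA$ with $e(\tau)=0$, then $\tau$ and $\pi/\tau$ are semistable. So the subobjects of $\pi$ in $\cB$ are exactly these $\tau$. They are bound by Lemma \ref{torsion}. Theorem \ref{bound} now completes the proof of (2). We also obtain the first claim of (3). For the second, recall that $e(\pi(\sigma))=0$. A non-zero proper subobject of $\pi(\sigma)$ is free by Theorem \ref{universal}, so it has $e>0$.

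It remains to prove that $\cB$ is noetherian. Let $C_{1}\subseteq C_{2}\subseteq\cdots\subseteq C$ be a chain in $\cB$. The integers $e(C_{n})$ are non-decreasing and at most $e(C)$, so we may assume that they are constant. After dividing by $C_{1}$, we may assume that all the $C_{n}$ lie in $\cS$. There is an exact sequence
\[
0\longrightarrow H^{0}(C)\longrightarrow C\longrightarrow H^{1}(C)[-1]\longrightarrow0
\]
in $\cB$, and $\Hom(C_{n},H^{1}(C)[-1])=0$. Hence each $C_{n}$ is a subobject of $H^{0}(C)$ in $\cB$. The kernel in $\cA$ of $C_{n}\to H^{0}(C)$ lies in $\cF\subseteq\cB$ and maps to zero, so it vanishes. Thus the $C_{n}$ form a chain of bound subrepresentations of $H^{0}(C)$. By Theorem \ref{bound} (1), the chain is stationary.
\end{proof}

\begin{example}
Let $p>3$ and $f>1$, and let $D$ be one of the cyclic diagrams of \cite{she22}. Its large term is a multiplicity-free direct sum of extensions of $\sigma_{i-1}^{[s]}$ by $\sigma_{i}$, for $1\leq i\leq n$, where $\sigma_{i}^{[s]}$ is the weight with character $\chi(\sigma_{i})^{s}$. By \eqref{euler},
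\[
e(D)=2\sum_{i=1}^{n}\big(\dim\sigma_{i}+\dim\sigma_{i}^{[s]}-q-1\big)<0.
\]
The weight $\sigma_{1}$ generates $H_{0}(D)$, and $T$ kills it by \eqref{formulas} and multiplicity-freeness. So $H_{0}(D)=\pi(\sigma_{1})/\tau$ with $\tau$ free and non-zero, and $H_{0}(D)\in\cT$. In $\cB$, the inclusion $\tau\to\pi(\sigma_{1})$ becomes an \emph{epimorphism}, with kernel $H_{0}(D)[-1]$. The infinitely many quotients of $\pi(\sigma_{1})$ given by cyclic diagrams are thus no longer quotients in $\cB$.
\end{example}

\section{Reduction modulo \texorpdfstring{$p$}{p}}

We finish by showing that $\cS$ receives the reductions of $p$-adic representations. Let $F$ and $L$ be finite extensions of $\Qp$. Let $\lambda$ be a uniformizer of $L$, and let $k$ be its residue field. Consider $\rho=\pi\otimes_{L}V$, where $\pi$ is an absolutely irreducible smooth principal series and $V$ is an absolutely irreducible algebraic representation of $\mathrm{Res}_{F/\Qp}\GL_{2}$. We assume that $\varpi$ acts trivially on $\rho$. The representation $\rho$ is irreducible \cite{pra01}. A \emph{lattice} in $\rho$ is a finitely generated $\mathcal{O}_{L}[G]$-submodule $\Theta$ which spans $\rho$, and we put $\overline{\Theta}=\Theta/\lambda\Theta$.

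The conjecture of \cite{bs07} predicts when $\rho$ has a $G$-invariant norm. For $F=\Qp$, the reductions of its lattices have finite length by \cite{bb10}. For other $F$ they need not, and they are hard to compute; see \cite{gp26} for a recent case.

\begin{theorem}\label{reduction}
Suppose that $\rho$ has a $G$-invariant norm. Then $\rho$ has a lattice $\Theta$ such that $\overline{\Theta}$ is semistable. The finitely many Jordan--H\"older factors of $\overline{\Theta}$ in $\cS$, counted with multiplicity, are the same for all such lattices.
\end{theorem}
\begin{proof}
Lemma \ref{pairs} holds over any coefficient ring. Formula \eqref{euler} and Lemma \ref{inequalities} hold over any field. None of them uses smoothness.

Let $K(n)$ be the $n$-th principal congruence subgroup, and let $I(n)$ be generated by $K(n)$ and $\Pi K(n)\Pi^{-1}$. By \cite[Theorem II.3.1]{ss97}, for large $n$ we have $\rho=H_{0}(D)$, where $D_{0}=\pi^{K(n)}\otimes V$ and $D_{1}=\pi^{I(n)}\otimes V$. Counting orbits on $\mathbb{P}^{1}(F)$ gives $\dim\pi^{K(n)}=(q+1)q^{n-1}$ and $\dim\pi^{I(n)}=2q^{n-1}$. Thus $e(D)=0$. As $\rho$ is irreducible, Lemma \ref{inequalities} (2) shows that every subdiagram of $D$ has $e\geq0$.

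Following Vign\'eras \cite{vig08}, define a \emph{model} $\Lambda$ of $D$ to be a $KZ$-stable $\mathcal{O}_{L}$-lattice $\Lambda_{0}\subseteq D_{0}$ such that $\Lambda_{1}=\Lambda_{0}\cap D_{1}$ is $N$-stable. The unit ball of an invariant norm provides a model. The reduction $\overline{\Lambda}$ of a model is a diagram over $k$. By Lemma \ref{pairs}, $H_{0}(\Lambda)$ is a lattice in $\rho$ with reduction $H_{0}(\overline{\Lambda})$. Let $m(\Lambda)\leq0$ be the minimum of $e$ on the subdiagrams of $\overline{\Lambda}$. If $m(\Lambda)=0$, then $H_{0}(\overline{\Lambda})$ is semistable by Lemma \ref{inequalities} (1). We find such a model by Langton's method \cite{lan75}.

Among the subdiagrams of $\overline{\Lambda}$ with $e=m(\Lambda)$, let $B$ have the largest total dimension. If $B$ generates $\tau$, then $B\subseteq\tau\cap\overline{\Lambda}$, and $e(\tau\cap\overline{\Lambda})\leq e(\tau)\leq e(B)$ by Lemma \ref{inequalities}. So $B=\tau\cap\overline{\Lambda}$ is saturated. Hence the preimage $\Lambda'\subseteq\Lambda$ of $B$ is again a model, and there is an exact sequence
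\[
0\longrightarrow\overline{\Lambda}/B\longrightarrow\overline{\Lambda'}\longrightarrow B\longrightarrow0.
\]
By the choice of $B$, all non-zero subdiagrams of $\overline{\Lambda}/B$ have $e>0$. Therefore every subdiagram $B'\subseteq\overline{\Lambda'}$ has $e(B')\geq m(\Lambda)$, and equality forces $B'\to B$ to be injective.

Choose $\Lambda$ so that $m(\Lambda)$ is as large as possible and, subject to this, so that $B$ has the smallest dimension. Repeating the construction gives models $\Lambda=\Lambda^{(0)}\supseteq\Lambda^{(1)}\supseteq\cdots$ and subdiagrams $B^{(j)}\subseteq\overline{\Lambda^{(j)}}$. By our choice, the maps $B^{(j+1)}\to B^{(j)}$ are isomorphisms. Fix $i\in\{0,1\}$ and put $c=\dim\overline{\Lambda}_{i}/B_{i}$. For $j\geq1$, the image of $\Lambda^{(j)}_{i}$ in $\overline{\Lambda}_{i}$ is $B_{i}$. So $\Lambda_{i}/\Lambda_{i}^{(j)}$ is generated by $c$ elements. It is killed by $\lambda^{j}$ and has length $jc$, so it is free of rank $c$ over $\mathcal{O}_{L}/\lambda^{j}$. By compactness, $\bigcap_{j}\Lambda_{i}^{(j)}$ has rank $\dim B_{i}$. These two intersections span a subdiagram of $D$ with $e=m(\Lambda)$. Hence $m(\Lambda)=0$, as required.

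Now let $\Theta$ and $\Theta'$ be two lattices with semistable reduction. After scaling, $\lambda^{j}\Theta\subseteq\Theta'\subseteq\Theta$ for some $j\geq0$. We argue by induction on $j$, the case $j=0$ being clear. The image $J$ of $\overline{\Theta'}\to\overline{\Theta}$ has $e(J)\geq0$ as a subobject and $e(J)\leq0$ as a quotient. So $J$ and $\overline{\Theta}/J$ lie in $\cS$. The reduction of $\Theta''=\Theta'+\lambda\Theta$ is an extension of $J$ by $\overline{\Theta}/J$. It is therefore semistable, with the same Jordan--H\"older factors as $\overline{\Theta}$. Since $\lambda^{j-1}\Theta''\subseteq\Theta'\subseteq\Theta''$, the induction hypothesis applies.
\end{proof}

\begin{remark}
When $\overline{\Theta}=\pi(\sigma)$, the list in Theorem \ref{reduction} has a single entry, although $\overline{\Theta}$ has infinite length as a representation if $F\neq\Qp$. We do not know which stable representations occur in these lists in general.
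\end{remark}

\begin{thebibliography}{DEG26}
\bibitem[BL94]{bl94} L. Barthel and R. Livn\'e, \emph{Irreducible modular representations of $\GL_2$ of a local field}, Duke Math. J. 75 (1994).
\bibitem[BB10]{bb10} L. Berger and C. Breuil, \emph{Sur quelques repr\'esentations potentiellement cristallines de $\GL_2(\Qp)$}, Ast\'erisque 330 (2010).
\bibitem[Ber74]{ber74} G. Bergman, \emph{Modules over coproducts of rings}, Trans. Amer. Math. Soc. 200 (1974).
\bibitem[BGP73]{bgp73} I. Bernstein, I. Gelfand and V. Ponomarev, \emph{Coxeter functors and Gabriel's theorem}, Russian Math. Surveys 28 (1973).
\bibitem[BV03]{bv03} A. Bondal and M. Van den Bergh, \emph{Generators and representability of functors in commutative and noncommutative geometry}, Mosc. Math. J. 3 (2003).
\bibitem[Bre03]{bre03} C. Breuil, \emph{Sur quelques repr\'esentations modulaires et $p$-adiques de $\GL_2(\Qp)$, I}, Compositio Math. 138 (2003).
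\bibitem[BP12]{bp12} C. Breuil and V. Pa\v{s}k\=unas, \emph{Towards a modulo $p$ Langlands correspondence for $\GL_2$}, Mem. Amer. Math. Soc. 216 (2012).
\bibitem[BS07]{bs07} C. Breuil and P. Schneider, \emph{First steps towards $p$-adic Langlands functoriality}, J. Reine Angew. Math. 610 (2007).
\bibitem[Bri08]{bri08} T. Bridgeland, \emph{Stability conditions on K3 surfaces}, Duke Math. J. 141 (2008).
\bibitem[CJS26]{cjs26} A. Chitrao, A. Jana and A. Soneji, \emph{On the $I(1)$-invariants: non-abelian Hecke algebra case}, arXiv:2604.20218.
\bibitem[Coh06]{coh06} P. M. Cohn, \emph{Free ideal rings and localization in general rings}, Cambridge University Press, 2006.
\bibitem[DEG22]{deg22} A. Dotto, M. Emerton and T. Gee, \emph{Localization of smooth $p$-power torsion representations of $\GL_2(\Qp)$}, arXiv:2207.04671.
\bibitem[DEG26]{deg26} A. Dotto, M. Emerton and T. Gee, \emph{A categorical $p$-adic Langlands correspondence for $\GL_2(\Qp)$}, arXiv:2603.26887.
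\bibitem[EGH22]{egh22} M. Emerton, T. Gee and E. Hellmann, \emph{An introduction to the categorical $p$-adic Langlands program}, arXiv:2210.01404.
\bibitem[GLS23]{gls23} E. Ghate, D. Le and M. Sheth, \emph{Non-admissible irreducible representations of $p$-adic $\GL_n$ in characteristic $p$}, Represent. Theory 27 (2023).
\bibitem[GP26]{gp26} E. Ghate and S. Pandey, \emph{Reductions of $\GL_2(\mathbb{Q}_{p^f})$-Banach spaces of slopes in $(0,1)$}, arXiv:2605.02654.
\bibitem[HRS96]{hrs96} D. Happel, I. Reiten and S. Smal\o, \emph{Tilting in abelian categories and quasitilted algebras}, Mem. Amer. Math. Soc. 120 (1996).
\bibitem[Hen19]{hen19} Y. Hendel, \emph{On the universal mod $p$ supersingular quotients for $\GL_2(F)$ over a general $F/\Qp$}, J. Algebra 519 (2019).
\bibitem[Her11]{her11} F. Herzig, \emph{The classification of irreducible admissible mod $p$ representations of a $p$-adic $\GL_n$}, Invent. Math. 186 (2011).
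\bibitem[Hu12]{hu12} Y. Hu, \emph{Diagrammes canoniques et repr\'esentations modulo $p$ de $\GL_2(F)$}, J. Inst. Math. Jussieu 11 (2012).
\bibitem[Kin94]{kin94} A. King, \emph{Moduli of representations of finite-dimensional algebras}, Quart. J. Math. 45 (1994).
\bibitem[Lan75]{lan75} S. Langton, \emph{Valuative criteria for families of vector bundles on algebraic varieties}, Ann. of Math. 101 (1975).
\bibitem[LS26]{ls26} D. Le and M. Singh, \emph{On the existence of nonadmissible irreducible smooth representations of $p$-adic $\GL_n$}, arXiv:2611.05552.
\bibitem[Pra01]{pra01} D. Prasad, appendix to P. Schneider and J. Teitelbaum, \emph{$U(\mathfrak{g})$-finite locally analytic representations}, Represent. Theory 5 (2001).
\bibitem[Sch14]{sch14} M. Schein, \emph{On the universal supersingular mod $p$ representations of $\GL_2(F)$}, J. Number Theory 141 (2014).
\bibitem[SS97]{ss97} P. Schneider and U. Stuhler, \emph{Representation theory and sheaves on the Bruhat--Tits building}, Publ. Math. IH\'ES 85 (1997).
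\bibitem[Schr15]{schr15} B. Schraen, \emph{Sur la pr\'esentation des repr\'esentations supersinguli\`eres de $\GL_2(F)$}, J. Reine Angew. Math. 704 (2015).
\bibitem[She22]{she22} M. Sheth, \emph{On irreducible supersingular representations of $\GL_2(F)$}, Pacific J. Math. 321 (2022).
\bibitem[Sho20]{sho20} J. Shotton, \emph{The category of finitely presented smooth mod $p$ representations of $\GL_2(F)$}, Doc. Math. 25 (2020).
\bibitem[Vig08]{vig08} M.-F. Vign\'eras, \emph{A criterion for integral structures and coefficient systems on the tree of $\mathrm{PGL}(2,F)$}, Pure Appl. Math. Q. 4 (2008).
\bibitem[Wu21]{wu21} Z. Wu, \emph{A note on presentations of supersingular representations of $\GL_2(F)$}, Manuscripta Math. 165 (2021).
\end{thebibliography}

\end{document}
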